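\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title{Regularity and unconditional uniqueness for the two-dimensional Navier--Stokes equations with $L^1$-vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the two-dimensional Navier--Stokes equations in vorticity form,
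$$
\partial_t\omega+u\cdot D\omega=\Delta\omega,\qquad \dv u=0,\qquad \curl u=\omega,
$$
when $\omega$ is only known to be a measure whose total variation is bounded in time. The nonlinear term is understood in the symmetrized sense of Delort and Schochet. We prove that every such weak solution, in any open subset of the plane, is smooth in the space variables. No smallness, sign, finite energy, or strong continuity in time is assumed. It follows that for each finite measure on $\R^2$, the Cauchy problem has exactly one weak solution in $L^\infty(0,T;\M(\R^2))$. This removes from the uniqueness theorem of Gallagher and Gallay the hypothesis that the vorticity is bounded at positive times.
\end{abstract}

\section{Introduction}

Let $\Omega$ be an open subset of $\R^2$ and let $0<T<\infty$. This paper concerns the Navier--Stokes equations in $(0,T)\times\Omega$, in velocity form
\begin{equation}\label{NS}
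\partial_tu-\Delta u+\dv(u\otimes u)+Dp=0,\qquad \dv u=0,
\end{equation}
and in vorticity form
\begin{equation}\label{V}
\partial_t\omega+u\cdot D\omega=\Delta\omega,\qquad \dv u=0,\qquad \omega=\curl u=D_1u_2-D_2u_1 .
\end{equation}
When $\Omega=\R^2$, we also consider the Cauchy problem for \eqref{V}, in which
\begin{equation}\label{C}
u=K*\omega,\qquad \omega(0)=\mu,\qquad\text{where}\quad K(x)=\frac{x^\perp}{2\pi|x|^2},\quad x^\perp=(-x_2,x_1).
\end{equation}
Here $\mu$ belongs to the space $\M(\R^2)$ of finite signed measures. The total variation norm $\|\mu\|=|\mu|(\R^2)$ is invariant under the scaling of the equations.

For every $\mu\in\M(\R^2)$, a solution of the Cauchy problem was constructed by Cottet \cite{Co}, Giga--Miyakawa--Osada \cite{GMO}, and Kato \cite{Ka}. Uniqueness was proved in \cite{GMO,Ka} when the atomic part of $\mu$ is small, by Ben-Artzi \cite{BA} and Brezis \cite{Br} when $\mu\in L^1$, and by Gallay--Wayne \cite{GW} when $\mu$ is a multiple of a Dirac mass. Gallagher and Gallay \cite{GG} then proved it for all $\mu$, among solutions such that
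\begin{equation}\label{GGclass}
\sup_{0<t<T}\|\omega(t)\|_{L^1}<\infty\qquad\text{and}\qquad \omega\in C\big((0,T);L^1(\R^2)\cap L^\infty(\R^2)\big).
\end{equation}
In all these theorems, the solutions are assumed to be better than the data at positive times. Weaker solutions are admitted in \cite{FHM} and \cite{BRZ}, but these papers still require integrability of $D\omega$, or of a power of $|\omega|$ greater than one. The problem of \emph{unconditional uniqueness} asks whether a bound on the total variation is enough by itself. To the best of our knowledge this has been open, even for solutions in $C([0,T];L^1(\R^2))$ with $\mu=0$.

The difficulty is that of an elliptic problem with $L^1$-data. If $\omega\in L^1$, then $K*\omega$ belongs to the Lorentz space $L^{2,\infty}$, and in general to nothing better. For instance (cf.\ \cite[Section 1]{KO}), if $0<a\le\frac12$ and
$$
\omega(x)=|x|^{-2}\big|\log|x|\big|^{-1-a}\ \text{ in } B_{1/2},\qquad \omega=0\ \text{ elsewhere},
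$$
then $|K*\omega|=a^{-1}|x|^{-1}|\log|x||^{-a}$ in $B_{1/2}$. Neither $u\otimes u$ nor $u\omega$ is integrable near the origin.

The nonlinear term nevertheless has a meaning, found by Delort \cite{De} and Schochet \cite{Sc}. For $\vp\in C_c^\infty(\R^2)$, put
$$
H_\vp(x,y)=\frac12K(x-y)\cdot\big(D\vp(x)-D\vp(y)\big)\quad\text{if } x\ne y,\qquad H_\vp(x,x)=0 .
$$
Then $|H_\vp|\le C\|D^2\vp\|_\infty$. Suppose that $u\in L^1_{loc}(\Omega;\R^2)$ is divergence-free and that $\omega=\curl u$ is a Radon measure. For an open set $U\Subset\Omega$, let $\omega_U$ be the restriction of $\omega$ to $U$. The field $h_U=u-K*\omega_U$ is harmonic in $U$, and for $\vp\in C_c^\infty(U)$ we define
\begin{equation}\label{Ndef}
\N(u;\vp)=\iint_{U\times U}H_\vp(x,y)\,d\omega(x)\,d\omega(y)+\int_U h_U\cdot D\vp\,d\omega .
\end{equation}
This number does not depend on $U$, and it agrees with the usual nonlinear term when $u\in L^2_{loc}$ (Lemma \ref{consistent}).

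We call $u\in L^1_{loc}((0,T)\times\Omega;\R^2)$ a \emph{weak solution} of \eqref{V} if $u(t)$ is divergence-free and $\omega(t)=\curl u(t)$ is a Radon measure for almost all $t$,
\begin{equation}\label{bound}
\esssup_{0<t<T}\Big(\|u(t)\|_{L^1(U)}+|\omega(t)|(U)\Big)<\infty\quad\text{for every open } U\Subset\Omega,
\end{equation}
and
\begin{equation}\label{weak}
\frac{d}{dt}\int\vp\,d\omega(t)=\int\Delta\vp\,d\omega(t)+\N(u(t);\vp)\quad\text{in }\mathcal D'(0,T)
\end{equation}
for all $\vp\in C_c^\infty(\Omega)$. The right side of \eqref{weak} is bounded in $t$. Hence $\omega$ has a representative that is continuous on $[0,T]$ when tested against $C_c(\Omega)$, and we always use this representative.

\medskip

Our first goal is the interior regularity of weak solutions. For $z=(t,x)$, we write $Q_r(z)=(t-r^2,t)\times B_r(x)$.

\begin{thm}\label{thm1}
Let $\Omega$ be any open subset of $\R^2$, and let $u$ be a weak solution of \eqref{V}. Then $D^ku\in L^\infty_{loc}((0,T)\times\Omega)$ for every $k\ge0$. Moreover, if $Q_r(z)\Subset(0,T)\times\Omega$ and
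$$
\esssup_{t-r^2<s<t}\Big(|\omega(s)|(B_r(x))+\|u(s)\|_{L^{2,\infty}(B_r(x))}\Big)\le\Lambda,
$$
then
$$
\sup_{Q_{r/2}(z)}|\omega|\le Cr^{-2},
$$
where $C=C(\Lambda)$.
\end{thm}

A field $u\in L^\infty(0,T;L^2(\Omega;\R^2))$ is a \emph{very weak solution} of \eqref{NS} if $\dv u=0$ and
$$
\int_0^T\!\!\int_\Omega\big(u\cdot(\partial_t\phi+\Delta\phi)+u\otimes u:D\phi\big)\,dx\,dt=0
$$
for all divergence-free $\phi\in C_c^\infty((0,T)\times\Omega;\R^2)$. Taking $\phi=a(t)D^\perp\vp$, where $D^\perp=(-D_2,D_1)$, we see that such a field satisfies \eqref{weak} as soon as it satisfies \eqref{bound}. If $\omega(t)\ge0$, then \eqref{bound} is automatic, because $\int\vp\,d\omega=-\int u\cdot D^\perp\vp\,dx$. Thus we obtain the following.

\begin{corollary}\label{cor1}
Let $u\in L^\infty(0,T;L^2(\Omega;\R^2))$ be a very weak solution of \eqref{NS}. Assume either that $\curl u\in L^\infty(0,T;\M(\Omega))$, or that $\curl u(t)\ge0$ for almost all $t$. Then $D^ku\in L^\infty_{loc}((0,T)\times\Omega)$ for every $k\ge0$.
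\end{corollary}

\begin{rmk}
No energy inequality is assumed, and $Du$ is not assumed to be square integrable. The hypothesis on $\omega$ is sharp in the Sobolev scale. Indeed, Cheskidov and Luo \cite{CL} constructed non-smooth, non-unique solutions on the torus with $u\in C((0,T];W^{s,1})$ for all $s<1$. See also \cite{BH} for non-uniqueness with gradients in the Hardy spaces $\mathcal H^p$, $p<1$.
\end{rmk}

Our second goal is the Cauchy problem. When $u=K*\omega$ with $\omega\in\M(\R^2)$, formula \eqref{Ndef} reduces to the integral of $H_\vp$ over $\R^2\times\R^2$.

\begin{thm}\label{thm2}
For each $\mu\in\M(\R^2)$, the problem \eqref{V}, \eqref{C} has exactly one weak solution with $\omega\in L^\infty(0,T;\M(\R^2))$. Moreover, this solution satisfies \eqref{GGclass}.
\end{thm}

If $u\in L^2(\R^2;\R^2)$ is divergence-free and $\curl u\in\M(\R^2)$, then $u-K*\curl u$ is a harmonic field in $L^{2,\infty}(\R^2)$, so it vanishes. Hence Theorem \ref{thm2} applies to solutions of finite energy.

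\begin{corollary}\label{cor2}
Let $u_1,u_2\in L^\infty(0,T;L^2(\R^2;\R^2))$ be very weak solutions of \eqref{NS} whose vorticities belong to $L^\infty(0,T;\M(\R^2))$. If $u_1(t)-u_2(t)\to0$ in distributions as $t\to0$, then $u_1=u_2$.
\end{corollary}

\begin{rmk}
The proofs of unconditional uniqueness for $u\in C([0,T];L^n)$ in \cite{FLT,LM} require the dimension $n$ to be at least three. On the two-dimensional torus, Lemari\'e-Rieusset \cite{LR} proved uniqueness for $u\in C([0,T);L^{2,1})$; see also \cite{CH,Ra}. Since $W^{1,1}\subset L^{2,1}$, his theorem covers solutions whose full gradient is continuous in $L^1$. It does not cover integrable vorticities, as the example above shows. Theorem \ref{thm2} includes all of these, as well as all curves of probability measures that satisfy \eqref{weak}. Its new content is that every weak solution lies in the class \eqref{GGclass}. For uniqueness within that class we use \cite{GG}.
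\end{rmk}

Some steps of the proof have counterparts in the work of Kim and Oh \cite{KO} on linear elliptic equations with $L^1$-data. They combine an estimate of Gerhardt type \cite{Ge}, which absorbs a critical term, with a bound obtained from the concave function $s/(1+s)$. They then pass to $L^1$-data by duality with a continuous solution of the adjoint problem. Their drift must belong to $L^{n,1}$, whereas ours is only in $L^{2,\infty}$ and depends on the solution, so these steps take a different form here.

Our estimate of Gerhardt type (Theorem \ref{key}) is
\begin{equation}\label{keyintro}
\left|\iint H_\vp\,d\omega\,d\omega\right|\le C(\vp)\,\|\omega\|\,[\omega],
\end{equation}
where $[\omega]$ is the largest value that $\omega$ takes on a smooth bump function of any width. We prove it by applying $s/(1+s)$ to the masses of squares. It is a substitute for the improved Sobolev inequality $\|u\|_{L^2}^2\le C\|Du\|_{L^1}\|u\|_{B^{-1}_{\infty,\infty}}$ (see \cite{CDPX,Le}), which fails when $Du$ is replaced by $\curl u$. Since \eqref{keyintro} is linear in $[\omega]$, it yields regularity wherever the mass is small. To remove the smallness, we choose a singular point at which the concentration of mass is nearly minimal. A duality argument shows that near this point the vorticity almost has one sign and almost collapses to a point vortex. The classical law for the moment of inertia then gives a contradiction.

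Section 2 collects the preliminaries, and Section 3 contains the proof of \eqref{keyintro}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5.

\section{Preliminaries}

We write $B_r=B_r(0)$, and denote the norms of $L^p(U)$ and $L^{p,q}(U)$ by $\|\cdot\|_{p;U}$ and $\|\cdot\|_{p,q;U}$. The set $U$ is omitted when it is $\R^2$. We fix two radial functions $\chi\in C_c^\infty(B_2)$ and $\varrho\in C_c^\infty(B_1)$ such that
$$
0\le\chi\le1,\qquad \chi=1\ \text{on } B_1,\qquad \int\varrho\,dx=1,\qquad\int|x|^2\varrho\,dx=0 .
$$
We put $\varrho_s(x)=s^{-2}\varrho(x/s)$ and $\chi_j(x)=\chi(2^jx)-\chi(2^{j+1}x)$. Thus $\chi_j$ is supported in $\{2^{-j-1}\le|x|<2^{1-j}\}$, and all moments of $\varrho$ of orders one and two vanish.

\subsection{Lorentz spaces and measures}

Since $K\in L^{2,\infty}$, we have
\begin{equation}\label{young}
\|K*\nu\|_{2,\infty}\le C\|\nu\|\qquad\text{for all }\nu\in\M(\R^2).
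\end{equation}
The duality between $L^{2,\infty}$ and $L^{2,1}$ and real interpolation (see \cite{BS}) give
\begin{equation}\label{holder}
\int_U|fg|\,dx\le C\|f\|_{2,\infty;U}\|g\|_{2,1;U}\le C\|f\|_{2,\infty;U}\|g\|_{1;U}^{1/2}\|g\|_{\infty;U}^{1/2}.
\end{equation}

Let $\T_r(x)$ be the set of all $\phi\in C_c^\infty(B_r(x))$ such that $r^k\|D^k\phi\|_\infty\le1$ for $0\le k\le3$. For a Radon measure $\nu$ on an open set $U$, define
$$
[\nu]_U=\sup\left\{\left|\int\phi\,d\nu\right| : \phi\in\T_r(x),\ B_r(x)\subset U\right\}.
$$
Clearly $[\nu]_U\le|\nu|(U)$.

\begin{lem}\label{mollify}
If $\phi\in\T_r(x)$ and $0<\delta\le1$, then
$$
\left|\int(\phi-\phi*\varrho_{\delta r})\,d\nu\right|\le C\delta\,[\nu]_{B_{4r}(x)} .
$$
\end{lem}

\begin{proof}
We may assume that $x=0$ and $r=1$. The function $\phi-\phi*\varrho_\delta$ is the uniformly convergent sum of the functions $\phi^s=\phi*(\varrho_{s/2}-\varrho_s)$ over $s=2^{-j}\delta$, $j\ge0$. The kernel $\varrho_{s/2}-\varrho_s$ and its derivatives annihilate polynomials of degree at most two. Taylor's formula therefore gives $\|D^k\phi^s\|_\infty\le Cs^{3-k}$ for $k\le3$. By a partition of unity, $\phi^s$ is a sum of at most $Cs^{-2}$ functions, each belonging to $Cs^3\T_s(y)$ for some disc $B_s(y)\subset B_4$. Hence $|\int\phi^s\,d\nu|\le Cs[\nu]_{B_4}$, and we sum over $s$.
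\end{proof}

\subsection{Weak solutions}

The next lemma is essentially contained in \cite{De,Sc}.

\begin{lem}\label{consistent}
Suppose that $u\in L^1_{loc}(\Omega;\R^2)$ is divergence-free and that $\omega=\curl u$ is a Radon measure. Then for all $\vp\in C_c^\infty(\Omega)$,
\begin{equation}\label{limit}
\N(u;\vp)=\lim_{s\to0}\int(\omega*\varrho_s)\,(u*\varrho_s)\cdot D\vp\,dx .
\end{equation}
In particular, $\N(u;\vp)$ is independent of $U$, and it equals $-\int u\otimes u:DD^\perp\vp\,dx$ if $u\in L^2_{loc}$.
\end{lem}

\begin{proof}
For small $s$, we have $\omega*\varrho_s=\omega_U*\varrho_s$ and $u*\varrho_s=K*\omega_U*\varrho_s+h_U$ on the support of $\vp$. The contribution of $h_U$ converges to the last term of \eqref{Ndef}. Since $K$ is odd, the other contribution equals $\iint_{U\times U}H^s\,d\omega\,d\omega$, where
$$
H^s(x,y)=\iint H_\vp(x+a,y+b)\varrho_s(a)\varrho_s(b)\,da\,db .
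$$
The functions $H^s$ are uniformly bounded and converge to $H_\vp$ off the diagonal. On the diagonal we use
$$
H_\vp(x+a,x+b)=\tfrac12K(a-b)\cdot D^2\vp(x)(a-b)+O(s).
$$
The first term integrates to zero, because $\varrho$ is radial and $e^\perp\cdot Ae$ has mean zero on the unit circle for every symmetric matrix $A$. So $H^s(x,x)\to0$, and \eqref{limit} follows by dominated convergence. For the last assertion, apply the identity $v\cdot D\curl v=\curl\dv(v\otimes v)$ to the divergence-free field $v=u*\varrho_s$.
\end{proof}

We record some properties of a weak solution $u$ that will be used repeatedly. For an open set $U\Subset\Omega$, the function $t\mapsto|\omega(t)|(U)$ is lower semicontinuous, so its essential upper bound holds at every time. By \eqref{bound} and \eqref{young}, the field $h_U(t)$ and all its derivatives are bounded on compact subsets of $U$, uniformly for almost all $t$. In particular, $u\in L^\infty(0,T;L^{2,\infty}(U))$ for every $U\Subset\Omega$. If $\vp$ is smooth on $[t_1,t_2]\times\Omega$ and has compact support, then \eqref{weak} gives
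\begin{equation}\label{weak2}
\left[\int\vp\,d\omega\right]_{t_1}^{t_2}=\int_{t_1}^{t_2}\left(\int(\partial_t\vp+\Delta\vp)\,d\omega+\N(u;\vp)\right)dt .
\end{equation}
Finally, weak solutions are preserved by translations, by reflections, and by the scaling $u\mapsto ru(r^2t,rx)$. This scaling leaves the quantities $|\omega|(U)$, $[\omega]_U$ and $\|u\|_{2,\infty;U}$ unchanged if $U$ is scaled accordingly.

The following is the classical bootstrap argument of Serrin \cite{Se}.

\begin{lem}\label{serrin}
Let $u$ be a weak solution of \eqref{V}, and suppose that $u\in L^\infty(I;L^p(B))$ for an open interval $I$, a disc $B$, and some $p>2$. Then $D^ku\in L^\infty_{loc}(I\times B)$ for every $k\ge0$. Moreover, $\omega$ is locally Lipschitz and satisfies \eqref{V} almost everywhere in $I\times B$.
\end{lem}

\begin{proof}
By Lemma \ref{consistent}, $\partial_t\omega-\Delta\omega=-\curl\dv(u\otimes u)$ in $I\times B$. Let $\zeta\in C_c^\infty(I\times B)$ equal $1$ on a smaller cylinder $Q$, and put
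$$
w(t)=\int_{-\infty}^te^{(t-s)\Delta}\,\mathbb P\dv(\zeta u\otimes u)(s)\,ds,
$$
where $\mathbb P$ is the Leray projection. Then $\curl(u+w)$ solves the heat equation in $Q$, and $u+w$ is divergence-free and bounded in $L^\infty_tL^1_x$ there. So all spatial derivatives of $u+w$ are locally bounded in $Q$.

The usual kernel estimates give $w\in L^\infty_tL^q_x$ whenever $p\le q\le\infty$ and $\frac2p-\frac1q<\frac12$. As $p>2$, finitely many repetitions show that $u$ is locally bounded. The same estimates show that $w$ has half a derivative more than $\zeta u\otimes u$ in the H\"older scale. Repeating again, we obtain the bounds for $D^ku$. The remaining assertions follow from the equation.
\end{proof}

\subsection{Two known results}

We use the De Giorgi--Nash--Moser estimates for divergence-free drifts in the following form.

\begin{lem}\label{DGNM}
Suppose that $\dv b=0$ in $Q_r(z)$, where $z=(t,x)$, and that $\|b(s)\|_{2,\infty;B_r(x)}\le\Lambda$ for almost all $s\in(t-r^2,t)$. If $w$ is a Lipschitz solution of $\partial_tw+b\cdot Dw=\Delta w$ in $Q_r(z)$, then
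$$
\sup_{Q_{r/2}(z)}|w|\le Cr^{-4}\int_{Q_r(z)}|w|\qquad\text{and}\qquad \osc_{Q_\rho(z)}w\le C\Big(\frac\rho r\Big)^\alpha\sup_{Q_r(z)}|w|
$$
for $0<\rho\le r$, where $C$ and $\alpha>0$ depend only on $\Lambda$.
\end{lem}

Indeed, the hypothesis implies that $\|b(s)\|_{3/2;B}\le C\Lambda\rho^{1/3}$ for every disc $B\subset B_r(x)$ of radius $\rho$. Under this Morrey condition, both estimates are due to Nazarov and Ural'tseva \cite[Section 3]{NU}; see also \cite{Os,SSSZ}. The first is stated in \cite{NU} with the $L^2$-mean, and the $L^1$-version follows by the standard interpolation argument (cf.\ \cite[Theorem 1.1]{AD}).

\begin{thm}[\cite{GG}; existence is from \cite{Co,GMO,Ka}]\label{GGthm}
For each $\mu\in\M(\R^2)$, there is exactly one function $\omega$ satisfying \eqref{GGclass} such that
\begin{equation}\label{mild}
\omega(t)=e^{(t-s)\Delta}\omega(s)-\int_s^t\dv e^{(t-\tau)\Delta}\big(\omega\,K*\omega\big)(\tau)\,d\tau\qquad(0<s<t<T)
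\end{equation}
and $\int\vp\,\omega(t)\,dx\to\int\vp\,d\mu$ as $t\to0$ for every continuous $\vp$ vanishing at infinity.
\end{thm}

\section{Gerhardt-type estimates for measures}

We first show that a finite measure can split only to a limited extent as the scale decreases. Let $\sigma$ be a finite nonnegative measure on $\R^2$, and put $S_\ell(z)=z+[-\frac\ell2,\frac\ell2)^2$. Divide such a square $S$ into $64^2$ congruent half-open squares, and let $S^*$ be one of them with the largest measure. Define
$$
\beta(S)=\sigma(S\setminus S^*)\qquad\text{and}\qquad d(S)=\min\big\{1,\ \beta(S),\ \sigma(S)\beta(S)\big\}.
$$

\begin{lem}\label{split}
For every finite nonnegative measure $\sigma$ on $\R^2$,
$$
\sum_{\ell\in2^{\mathbb Z}}\ell^{-2}\int_{\R^2}d(S_\ell(z))\,dz\le48\,\|\sigma\| .
$$
\end{lem}

\begin{proof}
Let $g(s)=s/(1+s)$. This function is subadditive, and $\frac12\min\{1,s\}\le g(s)\le s$ for $s\ge0$. Fix a square $S$. Let $a=\sigma(S)$, and let $a_1\ge a_2\ge\cdots$ be the measures of its $64^2$ subsquares. Since $a-a_i\ge a/2$ for $i\ge2$, we have
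\begin{equation}\label{concave}
\sum_ig(a_i)-g(a)=\sum_ig(a_i)\frac{a-a_i}{1+a}\ge\frac12g(a)\sum_{i\ge2}g(a_i)\ge\frac12g(a)g(\beta(S))\ge\frac18d(S).
\end{equation}
Now define
$$
E(\ell)=\ell^{-2}\int_{\R^2}g\big(\sigma(S_\ell(z))\big)\,dz .
$$
By Fubini's theorem, $0\le E(\ell)\le\|\sigma\|$. Integrating \eqref{concave} over all translates of $S$, we get
$$
\ell^{-2}\int_{\R^2}d(S_\ell(z))\,dz\le8\big(E(2^{-6}\ell)-E(\ell)\big).
$$
The sum of the right sides over $\ell\in2^{\mathbb Z}$ consists of six telescoping series, each at most $8\|\sigma\|$.
\end{proof}

\begin{thm}\label{key}
There is an absolute constant $C$ such that
$$
\left|\iint H_\vp(x,y)\,d\nu(x)\,d\nu(y)\right|\le C\,\|\vp\|_{C^8}\,\|\nu\|\,[\nu]_{B_8}
$$
for all $\nu\in\M(\R^2)$ and $\vp\in C_c^\infty(B_1)$.
\end{thm}

\begin{proof}
The function $H_\vp(x,y)$ vanishes unless $x$ or $y$ lies in $B_1$. If $[\nu]_{B_8}=0$, then $\nu=0$ on $B_8$ and there is nothing to prove. By homogeneity we may therefore assume that $[\nu]_{B_8}=\|\vp\|_{C^8}=1$. Put $\sigma=|\nu|$. By dominated convergence, the integral equals $I+\sum_{j\ge0}I_j$, where
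$$
I=\iint\big(1-\chi(x-y)\big)H_\vp\,d\nu\,d\nu\qquad\text{and}\qquad I_j=\iint\chi_j(x-y)H_\vp\,d\nu\,d\nu .
$$
By symmetry,
$$
I=\int\left(\int\big(1-\chi(x-y)\big)K(x-y)\cdot D\vp(x)\,d\nu(x)\right)d\nu(y).
$$
For each $y$, the inner integrand belongs to $C\T_1(0)$. Hence $|I|\le C\|\nu\|$.

Fix $j\ge0$ and let $r=2^{-j}$. For $z\in\R^2$, define
$$
f_z(x,y)=\varrho\Big(\frac{x-z}r\Big)\chi_j(x-y)H_\vp(x,y)\qquad\text{and}\qquad q(z)=\iint f_z\,d\nu\,d\nu,
$$
so that $I_j=r^{-2}\int q(z)\,dz$. The function $f_z$ is smooth and has compact support in $B_r(z)\times B_{3r}(z)$, and it vanishes where $|x-y|\le r/2$. It is identically zero unless $|z|<4$, in which case $B_{3r}(z)\subset B_8$. Writing $D\vp(x)-D\vp(y)$ as an integral of $D^2\vp$ along the segment from $y$ to $x$, we find that
\begin{equation}\label{fz}
r^k\|D^k_{x,y}f_z\|_\infty\le C\qquad\text{for }0\le k\le6 .
\end{equation}
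We claim that
\begin{equation}\label{claim}
|q(z)|\le C\,d(S),\qquad\text{where } S=S_{8r}(z)\supset B_{3r}(z).
\end{equation}

By \eqref{fz}, the functions $r^kD_x^kf_z(x,\cdot)$ belong to $C\T_{3r}(z)$ for $k\le3$. Hence the function $x\mapsto\int f_z(x,y)\,d\nu(y)$ belongs to $C\T_r(z)$, and so $|q(z)|\le C$.

Next, let $c$ be the centre of $S^*$, and put $\vartheta(x)=\chi(10(x-c)/r)$. Since $S^*$ has side $r/8$, we have $\vartheta=1$ on $S^*$. The support of $\vartheta$ has diameter less than $r/2$, so $f_z(x,y)\vartheta(x)\vartheta(y)=0$. Therefore
\begin{equation}\label{dec}
f_z(x,y)=\big(1-\vartheta(x)\big)f_z(x,y)+\big(1-\vartheta(y)\big)\vartheta(x)f_z(x,y).
\end{equation}
We integrate the first term in $y$ first, and the second term in $x$ first. In both cases the inner integral is bounded by $C[\nu]_{B_8}=C$, and the outer integral extends only over $S\setminus S^*$. Thus $|q(z)|\le C\beta(S)$. Taking absolute values in \eqref{dec} instead, we obtain $|q(z)|\le C\sigma(S)\beta(S)$. These three bounds prove \eqref{claim}.

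It now follows from Lemma \ref{split} that $\sum_j|I_j|\le C\|\nu\|$, which completes the proof.
\end{proof}

\begin{corollary}\label{keycor}
Let $u$ be as in Lemma \ref{consistent}, and let $B_8\subset U\Subset\Omega$. Then
$$
|\N(u;\vp)|\le C\Big(|\omega|(U)+\|h_U\|_{C^3(B_1)}\Big)[\omega]_{B_8}\|\vp\|_{C^8}
$$
for all $\vp\in C_c^\infty(B_1)$, where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
Apply Theorem \ref{key} to $\omega_U$, and note that $h_U\cdot D\vp$ belongs to $C\|h_U\|_{C^3(B_1)}\|\vp\|_{C^4}\T_1(0)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $u$ be a weak solution. We call a point of $(0,T)\times\Omega$ \emph{regular} if $\omega$ is bounded in some neighbourhood of it, and \emph{singular} otherwise. The set $\Sigma$ of singular points is relatively closed. Near a regular point $u$ is bounded, so Lemma \ref{serrin} applies there. We measure the concentration of mass at $z=(t,x)$ by
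$$
m(z)=\lim_{r\to0}\ \sup_{|s-t|<r}|\omega(s)|(B_r(x)).
$$
This number is finite and is invariant under scaling.

The first two lemmas show that a point is regular if $m$ is small there.

\begin{lem}\label{decay}
There are absolute constants $\theta\in(0,\frac18]$ and $\ep_0>0$ with the following property. Let $u$ be a weak solution on a time interval containing $[-1,0]$, let $B_8\subset U\Subset\Omega$, and suppose that
$$
|\omega(t)|(U)+\|h_U(t)\|_{C^3(B_1)}\le2\ep_0\quad\text{for almost all } t\in(-1,0).
$$
Then for all $\phi\in\T_\theta(0)$,
$$
\left|\int\phi\,d\omega(0)\right|\le\frac12\sup_{-1\le t\le0}[\omega(t)]_{B_8}.
$$
\end{lem}

\begin{proof}
Denote the supremum by $\eta$, and put $\tilde\phi=\phi*\varrho_{\theta^3}$. Then $\tilde\phi$ is supported in $B_{1/4}$, and $\|\tilde\phi\|_1\le C\theta^2$. By Lemma \ref{mollify},
$$
\left|\int(\phi-\tilde\phi)\,d\omega(0)\right|\le C\theta^2\eta .
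$$
For $-1\le t\le0$, let $w(t)=e^{-t\Delta}\tilde\phi$ and $\vp(t,x)=\chi(2x)w(t,x)$. Then $\vp(0)=\tilde\phi$ and $\|\vp(t)\|_{C^8}\le C(\theta)$. Each spatial derivative of $w$ is bounded by $C\|\tilde\phi\|_1$ when $t=-1$, and also when $|x|\ge\frac12$. Since $\partial_t\vp+\Delta\vp=0$ in $B_{1/2}$, both $\vp(-1)$ and $(\partial_t\vp+\Delta\vp)(t)$ belong to $C\theta^2\T_1(0)$. Hence \eqref{weak2} and Corollary \ref{keycor} give
$$
\left|\int\phi\,d\omega(0)\right|\le\big(C\theta^2+C(\theta)\ep_0\big)\eta .
$$
It remains to choose first $\theta$ and then $\ep_0$ sufficiently small.
\end{proof}

\begin{lem}\label{epsreg}
If $m(z_0)<\ep_0$, then $z_0$ is a regular point.
\end{lem}

\begin{proof}
Write $z_0=(t_0,x_0)$. Choose $R>0$ so that $U=B_R(x_0)\Subset\Omega$, $(t_0-R,t_0+R)\subset(0,T)$, and $|\omega(t)|(U)\le\ep_0$ for $|t-t_0|<R$. Put
$$
G=\{|t-t_0|<\tfrac R2,\ |x-x_0|<\tfrac R4\}\qquad\text{and}\qquad G'=\{|t-t_0|<\tfrac R4,\ |x-x_0|<\tfrac R8\}.
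$$
If we rescale $u$ by a factor $r$ about a point of $G$, then the $C^3(B_1)$-norm of the rescaled field $h_U$ is $O(r)$. So there is $r_0>0$ such that Lemma \ref{decay} applies to every such rescaling with $r\le r_0$. Thus, if we set
$$
\eta(z,r)=\sup_{t-r^2\le s\le t}[\omega(s)]_{B_{8r}(x)}\qquad\text{for } z=(t,x),
$$
then
\begin{equation}\label{onestep}
\left|\int\phi\,d\omega(t)\right|\le\frac12\eta(z,r)\qquad\text{for } z\in G,\ r\le r_0,\ \phi\in\T_{\theta r}(x).
\end{equation}
We take $r_0$ so small that $[t-r_0^2,t]\times B_{8r_0}(x)\subset G$ for all $(t,x)\in G'$.

Let $z=(t,x)\in G'$, $r\le r_0$, and $\kappa=\theta/16$. Suppose that $t-\kappa^2r^2\le s\le t$ and $B_\rho(y)\subset B_{8\kappa r}(x)$. Then $r'=\rho/\theta$ is at most $r/2$, and
$$
[s-r'^2,s]\times B_{8r'}(y)\subset[t-r^2,t]\times B_{8r}(x).
$$
Applying \eqref{onestep} at the point $(s,y)$ with radius $r'$, and taking the supremum over $s$, $y$ and $\rho$, we get $\eta(z,\kappa r)\le\frac12\eta(z,r)$. Since $\eta(z,r_0)\le\ep_0$, iteration gives $\gamma\in(0,1)$ such that
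\begin{equation}\label{morrey}
[\omega(t)]_{B_r(x)}\le Cr^\gamma\qquad\text{for }(t,x)\in G',\ r\le r_0 .
\end{equation}

Choose $j_0$ with $2^{1-j_0}\le r_0$, and put $v_j(t)=(\chi_jK)*\omega_U(t)$ for $j\ge j_0$. The field $u-\sum_{j\ge j_0}v_j$ is bounded on $G'$. We have $\|v_j(t)\|_1\le C2^{-j}$, while \eqref{morrey} gives $|v_j|\le C2^{j(1-\gamma)}$ on $G'$. With $p=2+\gamma$, it follows that
$$
\|v_j(t)\|_{p;B_{R/8}(x_0)}^p\le C2^{-j}\,2^{j(1-\gamma)(1+\gamma)}=C2^{-j\gamma^2}\qquad\text{for }|t-t_0|<R/4 .
$$
Hence $u\in L^\infty_tL^p_x(G')$, and $z_0$ is regular by Lemma \ref{serrin}.
\end{proof}

We next show that almost no mass is created during a short regular period, even at its initial instant. The argument by duality is a local form of the representation through fundamental solutions used in \cite{GMO,GG}.

\begin{lem}\label{mass}
Let $u$ be a weak solution in a neighbourhood of $[t_1,t_2]\times\overline{B_4}$, where $0<t_2-t_1\le1$. Suppose that $(t_1,t_2)\times B_3$ contains no singular points, and that
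$$
|\omega(t)|(B_4)+\|u(t)\|_{2,\infty;B_4}\le\Lambda\quad\text{for almost all } t\in(t_1,t_2).
$$
Then the following hold with $C=C(\Lambda)$.
\begin{enumerate}[{\upshape (i)}]
\item $|\omega(t,x)|\le C(t-t_1)^{-1}$ for $t_1<t<t_2$ and $x\in B_2$.
\item $|\omega(t_2)|(B_{1/2})\le|\omega(t_1)|(B_1)+C(t_2-t_1)^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $t_1=0$. Part (i) follows from Lemma \ref{DGNM} applied in $Q_r(t,x)$ with $r=\sqrt t/2$.

To prove (ii), fix $t\in(0,t_2)$. By (i) and \eqref{holder},
\begin{equation}\label{flux}
\int_{B_2}|u(s)||\omega(s)|\,dx\le Cs^{-1/2}\qquad\text{for almost all } s\in(0,t).
\end{equation}
We estimate $D\omega$ by the method of Boccardo and Gallou\"et \cite{BG}. Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(a)=(1+|a|)^{-3/2}$, so that $0\le\Phi(a)\le2|a|$. Multiplying \eqref{V} by $\chi\Phi'(\omega)$, we obtain
$$
\frac d{ds}\int\chi\Phi(\omega)\,dx+\int\frac{\chi|D\omega|^2}{(1+|\omega|)^{3/2}}\,dx=\int\Phi(\omega)(\Delta\chi+u\cdot D\chi)\,dx\le Cs^{-1/2}.
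$$
The time integral over $(0,t)$ of the second term is therefore at most $C$. By (i), we also have $\int_{B_1}(1+|\omega(s)|)^{3/2}dx\le Cs^{-1/2}$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{grad}
\int_0^t\!\!\int_{B_1}|D\omega|\,dx\,ds\le Ct^{1/4}.
\end{equation}
Put $\zeta(x)=\chi(2x)$. Then $w=\zeta\omega$ satisfies
$$
\partial_sw+u\cdot Dw-\Delta w=F,\qquad\text{where}\quad F=\omega(u\cdot D\zeta-\Delta\zeta)-2D\zeta\cdot D\omega .
$$
By \eqref{flux} and \eqref{grad}, the norm of $F$ in $L^1((0,t)\times B_1)$ is at most $Ct^{1/4}$.

Given $f\in C_c^\infty(B_{1/2})$ with $|f|\le1$, consider the adjoint problem
$$
\left\{
\begin{aligned}
\partial_s\vp+u\cdot D\vp+\Delta\vp&=0&&\text{in }(0,t)\times B_2,\\
\vp&=0&&\text{on }(0,t)\times\partial B_2,\\
\vp(t)&=f&&\text{in }B_2 .
\end{aligned}
\right.
$$
For each $\tau>0$, the drift $u$ and its spatial derivatives are bounded on $[\tau,t]\times\overline{B_2}$. So this problem has a locally Lipschitz solution $\vp$, and $|\vp|\le1$ by the maximum principle. By Lemma \ref{DGNM} with time reversed, $\vp$ is uniformly H\"older continuous on $(0,t/2)\times B_1$. Hence $\vp(s)$ converges uniformly on $B_1$ to a continuous function $\vp_0$ as $s\to0$. Since $\dv u=0$, we have
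$$
\int f\omega(t)\,dx=\int\zeta\vp(s)\omega(s)\,dx+\int_s^t\!\!\int F\vp\,dx\,d\tau\qquad\text{for }0<s<t .
$$
As $s\to0$, the first term on the right converges to $\int\zeta\vp_0\,d\omega(0)$, which is at most $|\omega(0)|(B_1)$. Taking the supremum over $f$, we obtain
$$
|\omega(t)|(B_{1/2})\le|\omega(0)|(B_1)+Ct^{1/4}.
$$
Part (ii) follows by lower semicontinuity as $t\to t_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
It suffices to show that $\Sigma$ is empty, since both assertions then follow from Lemmas \ref{serrin} and \ref{DGNM}. Suppose that $\Sigma\neq\emptyset$, and put $m_*=\inf_\Sigma m$. By Lemma \ref{epsreg}, $\ep_0\le m_*<\infty$.

Let $0<\ep<\min\{1,\ep_0/10\}$ be a number to be fixed at the end, depending only on $m_*$. Choose $z_0\in\Sigma$ with $m(z_0)<m_*+\ep$. After a translation and a scaling, we may assume that $z_0=(0,0)$, that $u$ is a weak solution in a neighbourhood of $[-1,1]\times\overline{B_4}$, and that
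\begin{equation}\label{budget}
|\omega(t)|(B_4)\le m_*+\ep\qquad\text{for }|t|\le1 .
\end{equation}
Let $\Gamma=\omega(0)(\{0\})$. A reflection changes the sign of the vorticity, so we may also assume that $\Gamma\ge0$.

\medskip\noindent
\emph{Step 1.} We claim that
\begin{equation}\label{atom}
|\omega(t)|(B_4\setminus\{x\})\le\ep\qquad\text{whenever }(t,x)\in\Sigma,\ |t|<1,\ x\in B_4 .
\end{equation}
Indeed, since $m(t,x)\ge m_*$, there are $t_k\to t$ and $r_k\to0$ such that
$$
\liminf_{k\to\infty}|\omega(t_k)|(B_{r_k}(x))\ge m_* .
$$
For each $r>0$, it follows from \eqref{budget} and lower semicontinuity that
$$
|\omega(t)|\big(B_4\setminus\overline{B_r(x)}\big)\le\liminf_{k\to\infty}|\omega(t_k)|\big(B_4\setminus\overline{B_r(x)}\big)\le\ep .
$$
Letting $r\to0$ proves \eqref{atom}.

\medskip\noindent
\emph{Step 2.} Let $Z$ be the set of all $t\in[-1,1]$ such that $\{t\}\times\overline{B_3}$ meets $\Sigma$. This set is closed and contains $0$. By \eqref{atom}, $|\int\chi\,d\omega(0)|\le\Gamma+\ep$. By continuity, there is $\tau\in(0,\frac12)$ such that $|\int\chi\,d\omega(t)|\le\Gamma+2\ep$ for $|t|\le\tau$.

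Suppose that $t\in Z$ and $|t|\le\tau$. By \eqref{atom}, the restriction of $\omega(t)$ to $B_4$ differs from some measure $\Gamma_t\delta_{x_t}$ by at most $\ep$ in total variation. Hence $|\Gamma_t|\chi(x_t)\le\Gamma+3\ep$, and so
\begin{equation}\label{singtime}
|\omega(t)|(B_1)\le\Gamma+4\ep\qquad\text{for } t\in Z\cap[-\tau,\tau].
\end{equation}
Let $C$ be the constant of Lemma \ref{mass} corresponding to a bound $\Lambda$ valid on $(-1,1)$. We decrease $\tau$ so that $C(2\tau)^{1/4}\le\ep$. Then
\begin{equation}\label{alltime}
|\omega(t)|(B_{1/2})\le\Gamma+5\ep\qquad\text{whenever } t_1\in Z\ \text{ and }\ -\tau\le t_1\le t\le\tau .
\end{equation}
To see this, let $t'$ be the largest element of $Z\cap[t_1,t]$. If $t'=t$, we use \eqref{singtime}. Otherwise we apply Lemma \ref{mass} (ii) on $[t',t]$, and then \eqref{singtime} at the time $t'$.

\medskip\noindent
\emph{Step 3.} Suppose that $Z\cap[-\tau,0)$ is empty. By Lemma \ref{mass} (i), $\omega$ is then bounded on $(-\tau/2,0)\times B_2$, and in particular $\Gamma=0$. Together with \eqref{alltime} for $t_1=0$, this gives $m(z_0)\le5\ep<\ep_0$, contrary to Lemma \ref{epsreg}.

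Hence there exists $t_1\in Z\cap[-\tau,0)$. Now \eqref{alltime} holds for all $t\in[t_1,\tau]$, so that $\ep_0\le m(z_0)\le\Gamma+5\ep$. Therefore
\begin{equation}\label{Gamma}
\Gamma\ge\ep_0/2 .
\end{equation}

\medskip\noindent
\emph{Step 4.} Fix $\phi\in C_c^\infty(B_2)$ such that $0\le\phi\le1$, $\phi=1-\frac12|x|^2$ in $B_1$, and $\phi\le\frac12$ outside $B_1$. Let $U=B_{1/2}$. For $0<r<\min\{\frac18,|t_1|^{1/2}\}$, define $\phi_r(x)=\phi(x/r)$ and
$$
y(t)=\Gamma+5\ep-\int\phi_r\,d\omega(t)\qquad(-r^2\le t\le0).
$$
The function $y$ is Lipschitz, and $y(0)\le6\ep$ by \eqref{atom}. By \eqref{alltime},
\begin{equation}\label{ypos}
y(t)\ge\int_U(1-\phi_r)\,d|\omega(t)|\ge\frac12|\omega(t)|(U\setminus B_r)\ge0 .
\end{equation}
Consequently,
\begin{equation}\label{core}
\omega(t)(B_r)=\int\phi_r\,d\omega(t)+\int_{B_r}(1-\phi_r)\,d\omega(t)-\int_{U\setminus B_r}\phi_r\,d\omega(t)\ge\Gamma-4y(t).
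\end{equation}

In $B_r$ we have $\Delta\phi_r=-2r^{-2}$. Moreover, $H_{\phi_r}$ vanishes on $B_r\times B_r$, because $D\phi_r(x)-D\phi_r(x')$ is parallel to $x-x'$ there. Elsewhere, both $\Delta\phi_r$ and $H_{\phi_r}$ are bounded by $Cr^{-2}$. Finally, $h_U$ is bounded on $B_{1/4}$, so $|\int h_U\cdot D\phi_r\,d\omega|\le C'r^{-1}$ with $C'$ independent of $r$. Using \eqref{weak}, and then \eqref{budget}, \eqref{ypos} and \eqref{core}, we obtain
$$
r^2y'\ge2\,\omega(B_r)-C\big(1+|\omega|(U)\big)|\omega|(U\setminus B_r)-C'r\ge2\Gamma-C_1y-C'r
$$
almost everywhere in $(-r^2,0)$, where $C_1>0$ depends only on $m_*$.

Choose $r$ so small that $C'r\le\Gamma$. Then $r^2y'+C_1y\ge\Gamma$. We multiply by $r^{-2}e^{C_1t/r^2}$ and integrate over $(-r^2,0)$. Since $y(-r^2)\ge0$, it follows from \eqref{Gamma} that
$$
6\ep\ge y(0)\ge\frac{1-e^{-C_1}}{C_1}\,\Gamma\ge\frac{1-e^{-C_1}}{2C_1}\,\ep_0 .
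$$
The right side is positive and depends only on $m_*$, so this is false for sufficiently small $\ep$. Hence $\Sigma$ is empty, and Theorem \ref{thm1} is proved.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
The solution given by Theorem \ref{GGthm} has a bounded velocity at positive times. It is therefore a weak solution by Lemma \ref{consistent}, which proves existence.

Now let $\omega$ be any weak solution of \eqref{V}, \eqref{C} with $\|\omega(t)\|\le M$ for all $t$. By \eqref{young}, $\|u(t)\|_{2,\infty}\le CM$. Applying Theorem \ref{thm1} in the cylinders $Q_r(t,x)$ with $r=\sqrt t/2$, we find that
$$
\|\omega(t)\|_1\le M\qquad\text{and}\qquad\|\omega(t)\|_\infty\le C(M)\,t^{-1}\qquad\text{for }0<t<T .
$$
By \eqref{holder}, we then have $\|u(t)\|_\infty\le C(M)t^{-1/2}$. Hence $u\omega\in L^\infty(s,T;L^1\cap L^\infty)$ for every $s>0$, and $\omega$ is a bounded solution of
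$$
\partial_t\omega-\Delta\omega=-\dv(u\omega)\qquad\text{in }(s,T)\times\R^2 .
$$
Uniqueness of bounded solutions of the heat equation gives \eqref{mild}, and this formula shows that $\omega\in C((0,T);L^1\cap L^\infty)$. Thus $\omega$ satisfies \eqref{GGclass}.

Finally, $\int\vp\,\omega(t)\,dx\to\int\vp\,d\mu$ as $t\to0$ for every $\vp\in C_c(\R^2)$. Since $\|\omega(t)\|_1\le M$, the same holds for every continuous $\vp$ vanishing at infinity. By Theorem \ref{GGthm}, $\omega$ is determined by $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
D.~Albritton and H.~Dong, \emph{Regularity properties of passive scalars with rough divergence-free drifts}, arXiv:2107.12511.

\bibitem{BRZ}
V.~Barbu, M.~R\"ockner, and D.~Zhang, \emph{Uniqueness of distributional solutions to the 2D vorticity Navier--Stokes equation and its associated nonlinear Markov process}, arXiv preprint, 2023.

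\bibitem{BA}
M.~Ben-Artzi, \emph{Global solutions of two-dimensional Navier--Stokes and Euler equations}, Arch. Rational Mech. Anal. \textbf{128} (1994), 329--358.

\bibitem{BS}
C.~Bennett and R.~Sharpley, \emph{Interpolation of Operators}, Academic Press, Boston, 1988.

\bibitem{BG}
L.~Boccardo and T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.

\bibitem{Br}
H.~Brezis, \emph{Remarks on the preceding paper by M.~Ben-Artzi}, Arch. Rational Mech. Anal. \textbf{128} (1994), 359--360.

\bibitem{BH}
J.~Burczak and A.~Hidalgo-Torn\'e, \emph{Pathological solutions of Navier--Stokes equations on $\mathbb T^2$ with gradients in Hardy spaces}, arXiv preprint, 2025.

\bibitem{CH}
A.~Cheskidov and H.~Hou, \emph{On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations}, arXiv:2603.03666.

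\bibitem{CL}
A.~Cheskidov and X.~Luo, \emph{$L^2$-critical nonuniqueness for the 2D Navier--Stokes equations}, arXiv:2105.12117.

\bibitem{CDPX}
A.~Cohen, R.~DeVore, P.~Petrushev, and H.~Xu, \emph{Nonlinear approximation and the space $BV(\R^2)$}, Amer. J. Math. \textbf{121} (1999), 587--628.

\bibitem{Co}
G.-H.~Cottet, \emph{\'Equations de Navier--Stokes dans le plan avec tourbillon initial mesure}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 105--108.

\bibitem{De}
J.-M.~Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. \textbf{4} (1991), 553--586.

\bibitem{FHM}
N.~Fournier, M.~Hauray, and S.~Mischler, \emph{Propagation of chaos for the 2D viscous vortex model}, J. Eur. Math. Soc. \textbf{16} (2014), 1423--1466.

\bibitem{FLT}
G.~Furioli, P.~G. Lemari\'e-Rieusset, and E.~Terraneo, \emph{Unicit\'e dans $L^3(\R^3)$ et d'autres espaces fonctionnels limites pour Navier--Stokes}, Rev. Mat. Iberoamericana \textbf{16} (2000), 605--667.

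\bibitem{GG}
I.~Gallagher and Th.~Gallay, \emph{Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity}, Math. Ann. \textbf{332} (2005), 287--327.

\bibitem{GW}
Th.~Gallay and C.~E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. \textbf{255} (2005), 97--129.

\bibitem{Ge}
C.~Gerhardt, \emph{Stationary solutions to the Navier--Stokes equations in dimension four}, Math. Z. \textbf{165} (1979), 193--197.

\bibitem{GMO}
Y.~Giga, T.~Miyakawa, and H.~Osada, \emph{Two-dimensional Navier--Stokes flow with measures as initial vorticity}, Arch. Rational Mech. Anal. \textbf{104} (1988), 223--250.

\bibitem{Ka}
T.~Kato, \emph{The Navier--Stokes equation for an incompressible fluid in $\R^2$ with a measure as the initial vorticity}, Differential Integral Equations \textbf{7} (1994), 949--966.

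\bibitem{KO}
H.~Kim and J.~Oh, \emph{Dirichlet problems for second order linear elliptic equations with $L^1$-data}, arXiv preprint, September 2022.

\bibitem{Le}
M.~Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. \textbf{10} (2003), 659--669.

\bibitem{LR}
P.~G. Lemari\'e-Rieusset, \emph{Highly singular (frequentially sparse) steady solutions for the 2D Navier--Stokes equations on the torus}, arXiv:2402.07534.

\bibitem{LM}
P.-L.~Lions and N.~Masmoudi, \emph{Uniqueness of mild solutions of the Navier--Stokes system in $L^N$}, Comm. Partial Differential Equations \textbf{26} (2001), 2211--2226.

\bibitem{NU}
A.~I. Nazarov and N.~N. Ural'tseva, \emph{The Harnack inequality and related properties for solutions to elliptic and parabolic equations with divergence-free lower-order coefficients}, St. Petersburg Math. J. \textbf{23} (2012), 93--115; arXiv:1011.1888.

\bibitem{Os}
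H.~Osada, \emph{Diffusion processes with generators of generalized divergence form}, J. Math. Kyoto Univ. \textbf{27} (1987), 597--619.

\bibitem{Ra}
A.~F. Radu, \emph{Uniqueness in Lorentz spaces of the 2d Navier--Stokes equation}, arXiv:2603.02354.

\bibitem{Sc}
S.~Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations \textbf{20} (1995), 1077--1104.

\bibitem{SSSZ}
G.~Seregin, L.~Silvestre, V.~\v Sver\'ak, and A.~Zlato\v s, \emph{On divergence-free drifts}, J. Differential Equations \textbf{252} (2012), 505--540.

\bibitem{Se}
J.~Serrin, \emph{On the interior regularity of weak solutions of the Navier--Stokes equations}, Arch. Rational Mech. Anal. \textbf{9} (1962), 187--195.

\end{thebibliography}

\end{document}
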